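\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\alph*)}}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
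\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[The Weak-$*$ Spectral Theorem for Bimodules]
{Cartan MASAs and the Failure of the Weak-$*$ Spectral Theorem for
Bimodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donsig, Fuller and Pitts classified Cartan pairs by extensions of
inverse semigroups, and showed that the Bures-closed bimodules over a
Cartan MASA correspond to the spectral sets of the underlying inverse
monoid. The analogous statement for weak-$*$ closed bimodules was
asserted by Muhly, Saito and Solel in 1988, but has remained unproved.
We show that it is false. For a free probability measure preserving
action of $\SL_d(\bbZ)$, $d\ge2$, it holds if and only if $d=2$. The
proof produces an element of $C^*_r(\SL_3(\bbZ))$ lying outside the
weak-$*$ closed span of its own Fourier support, so the Fourier algebra
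of $\SL_3(\bbZ)$ fails Ditkin's condition at infinity. We also show
that, in every Cartan pair, the weak-$*$ statement is true for the
subdiagonal algebras containing the MASA.
\end{abstract}

\maketitle

\section{Introduction}

A space of $n\times n$ matrices which is a bimodule over the diagonal
matrices consists of all matrices supported on a fixed set of positions.
Feldman and Moore~\cite{FM} showed that a separably acting von Neumann
algebra $\M$ with a Cartan MASA $\D$ is again an algebra of matrices,
indexed now by a measured equivalence relation. In 1988, Muhly, Saito
and Solel~\cite[Theorem~2.5]{MSS} asserted the corresponding description
of bimodules: every weak-$*$ closed $\D$-bimodule in $\M$ consists of
all operators supported on some measurable subset of the relation. This
became known as the Spectral Theorem for Bimodules. Its proof has a gap.

Donsig, Fuller and Pitts~\cite{DFP} replaced the equivalence relation by
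an inverse monoid $\cS$ and classified all Cartan pairs by extensions of
such monoids. Building on work of Cameron, Pitts and
Zarikian~\cite{CPZ}, they showed that the bimodules which are closed in
the \emph{Bures} topology correspond exactly to the spectral sets of
$\cS$~\cite[Theorem~6.3]{DFP}. They later extended both results to
Cartan triples~\cite{DFP2}, and recorded there that the weak-$*$ version
was still open for Cartan pairs. That version is known for hyperfinite
relations, by Fulman~\cite[Theorem~15.18]{Fulman}. It is also known for
crossed products by groups with the approximation property of Haagerup
and Kraus~\cite{HK}, by Cameron and Smith~\cite[Theorem~2.4]{CS}; see
also~\cite{CN}.

The purpose of this paper is to settle the question. We show in
Theorem~\ref{T:main} that the weak-$*$ version fails for \emph{every}
free probability measure preserving action of \emph{every} countable
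group containing a finite index subgroup of $\SL_3(\bbZ)$. In these
examples a single spectral set carries a family of weak-$*$ closed
bimodules which is order isomorphic to the projection lattice of $\D$.
Moreover, the lattice of weak-$*$ closed bimodules is not modular, so it
is not even abstractly isomorphic to a lattice of spectral sets. For
actions of $\SL_d(\bbZ)$ this determines the exact range of validity of
the theorem (Corollary~\ref{C:SLd}). It also gives counterexamples in
factors of every type other than type~I (Corollary~\ref{C:types}).

The source of these examples is a result about the group
$\Gamma=\SL_3(\bbZ)$. In Theorem~\ref{T:group} we construct
$X\in C^*_r(\Gamma)$ and $y$ in the Fourier algebra $A(\Gamma)$ which
have disjoint supports and yet satisfy $\langle X,y\rangle=1$. In
particular, $y\notin\overline{yA(\Gamma)}$. Whether this can happen in
the Fourier algebra of any locally compact group is a question going
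back to Eymard's work~\cite{Eymard}; see~\cite{KL}. We know of no
earlier example.

Here is an outline of the construction. Lafforgue and de la
Salle~\cite{LdlS} proved that $\Gamma$ lacks the approximation property.
This excludes a single summation method for all Fourier series with
operator coefficients, but it does not exclude approximating each
scalar series in its own way. In Section~\ref{S:telescope} we obtain an
explicit form of the obstruction: a countable family of pairs
$(f_j,\varphi_j)$ such that $\sum_j f_j\varphi_j$ vanishes at every
point, while the pairings $\sum_g f_j(g)\varphi_j(g)$ add up to~$1$. We
use convolutions of uniform measures on root subgroups, modified one
factor at a time inside Heisenberg subgroups. This method is due to
Oppenheim~\cite{Opp} and was developed by de Laat and de la
Salle~\cite{dLdlS}. Our variation is to keep one factor enormously
longer than the number of pairs in play. In Section~\ref{S:separate},
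which is the main new step, that extra room lets us merge the whole
family into a single pair with disjoint supports. The combination of a
telescoping sum with random signs goes back to the work of
Enflo~\cite{Enflo} and Davie~\cite{Davie} on the approximation problem.

Muhly, Saito and Solel used their spectral theorem to deduce that every
subdiagonal algebra containing $\D$ is maximal subdiagonal. This
assertion is left open in~\cite{DFP}, where only the maximal subdiagonal
algebras are classified. In Theorem~\ref{T:subdiag} we derive it, for
all Cartan pairs, from a theorem of Xu~\cite{Xu}. Thus the maximality
hypothesis can be removed from~\cite[Theorem~6.10]{DFP}.

\section{Preliminaries}

We collect what we need about bimodules and Fourier algebras, and prove
a norm estimate for random convolution operators. All constants implied
by the notation $O(\cdot)$ are absolute.

\subsection{Cartan pairs and spectral sets}

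Let $\D$ be a MASA in a von Neumann algebra $\M$, and let $\G$ be the
inverse semigroup of partial isometries $v\in\M$ with
$v\D v^*\cup v^*\D v\subseteq\D$. Then $(\M,\D)$ is a \emph{Cartan pair}
if $\G$ has weak-$*$ dense span and there is a faithful normal
conditional expectation $E:\M\to\D$. Identify $v,w\in\G$ when
$vdv^*=wdw^*$ for all $d\in\D$; in that case $w\in v\D$. The quotient is
the \emph{Cartan inverse monoid} $\cS$ of the pair, and $q:\G\to\cS$
denotes the quotient map.

A \emph{spectral set} is a subset of $\cS$ which is hereditary for the
natural order and closed under joins of orthogonal families. The
spectral sets form a lattice. The meet is intersection, and the join
$A_1\veebar A_2$ consists of the elements $s_1\vee s_2$ with
$s_i\in A_i$ orthogonal~\cite[Section~6]{DFP}. Since spectral sets are
hereditary, this lattice is distributive.

The \emph{Bures topology} is given by the seminorms
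$x\mapsto\psi(E(x^*x))^{1/2}$, $\psi\in\D_*^+$. It is weaker than the
$\sigma$-strong topology, so Bures-closed subspaces are weak-$*$ closed.
For a weak-$*$ closed $\D$-bimodule $B\subseteq\M$, put
$\Theta(B)=q(B\cap\G)$.

\begin{theorem}\label{T:known}
Let $(\M,\D)$ be a Cartan pair.
\begin{enumerate}
\item \textup{\cite[Theorem~6.3]{DFP}} The map $\Theta$ is a lattice
isomorphism from the Bures-closed $\D$-bimodules onto the spectral sets.
\item \textup{\cite[Theorem~2.5.1]{CPZ}} A weak-$*$ closed
$\D$-bimodule contains the same elements of $\G$ as its Bures closure.
\end{enumerate}
\end{theorem}

We say that the \emph{weak-$*$ Spectral Theorem} holds for $(\M,\D)$ if
$\Theta$ is one-to-one on the weak-$*$ closed $\D$-bimodules, or
equivalently, if all of them are Bures-closed. For separably acting
$\M$, this is the assertion of Muhly, Saito and Solel;
see~\cite{CPZ,DFP}.

\subsection{Fourier algebras}

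Let $\Lambda$ be a discrete group with left regular representation
$\lambda$ and group von Neumann algebra $L(\Lambda)$. The Fourier
coefficients of $X\in L(\Lambda)$ are written $\widehat X(g)$. For a
finitely supported function $f$ we put $\lambda(f)=\sum_gf(g)\lambda_g$
and $\norm f_\lambda=\norm{\lambda(f)}\le\norm f_1$. Convolution is
written $*$, and group elements are identified with point masses.
Juxtaposition of functions means the pointwise product.

The Fourier algebra $A(\Lambda)$ is the predual of $L(\Lambda)$, with
$\langle\lambda(f),\varphi\rangle=\sum_gf(g)\varphi(g)$. We use the
following standard facts~\cite{Eymard,KL}. The norms
$\norm\cdot_\lambda$ and $\norm\cdot_A$ are unchanged by left and right
translation, and by extension by zero from a subgroup. If $\chi$ lies in
the Fourier--Stieltjes algebra $B(\Lambda)$, then
\[
\norm{\chi f}_\lambda\le\norm\chi_B\norm f_\lambda
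\quad\text{and}\quad
\norm{\chi\varphi}_A\le\norm\chi_B\norm\varphi_A .
\]
Composition with a translation or a group homomorphism does not increase
$\norm\cdot_B$. Finally, the indicator function of an interval of length
$K\ge2$ in $\bbZ$, or of any interval in $\bbZ/K\bbZ$, has $B$-norm
$O(\log K)$.

\subsection{Random convolution operators}

From now on $\Gamma=\SL_3(\bbZ)$. We write $\norm g$ for the operator
norm of a $3\times3$ matrix, and put
$\Gamma_R=\{g\in\Gamma:\norm g\le R\}$. For
$\Omega\subseteq\SL_3(\bbR)$, let $P(\Omega)$ be the projection of
$\ell^2(\Gamma)$ onto $\ell^2(\Gamma\cap\Omega)$. The next lemma is a
quantitative instance of operator norm localization in the sense
of~\cite{CTWY}.

\begin{lemma}\label{L:local}
There is a constant $c$ such that if $R\ge2$ and $f$ is supported in
$\Gamma_R$, then
$\norm f_\lambda\le12\norm{P(\Gamma_{R^c})\lambda(f)P(\Gamma_{R^c})}$.
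\end{lemma}

\begin{proof}
Write $\SL_3(\bbR)=\SO(3)\,U$, where $U$ consists of the products $an$
with $a$ positive diagonal and $n$ upper unitriangular. In these
coordinates $da\,dn$ is a left Haar measure on $U$. The set
\[
F(\rho,L)=\{an:\rho^{-1}\le a_{ii}\le\rho,\ \
|n_{12}|,|n_{23}|\le L,\ \ |n_{13}|\le L^2\}
\]
has measure proportional to $(\log\rho)^2L^4$. Put $F=F(R,R^5)$ and
$F'=F(R^3,2R^5)$, so that $|F'|=144|F|$. Let $\Omega=\SO(3)F$ and
$\Omega'=\SO(3)F'$.

If $\norm{a'n'}\le R$, then $R^{-2}\le a'_{ii}\le R$ and
$|n'_{ij}|\le R^3$. So for $an\in F$ we have
$a'n'an=(a'a)(a^{-1}n'a)n\in F'$. Hence
$\Gamma_R\Omega\subseteq\Omega'$.

For $u\in U$, let $P_u=P(\Omega u^{-1})$ and $P'_u=P(\Omega'u^{-1})$.
Then $P_u\le P_u'$ and $\lambda(f)P_u=P'_u\lambda(f)P_u$. For each
$g\in\Gamma$, the set $\{u:gu\in\Omega\}$ is a left translate of $F$.
Thus $\int P_u\,du=|F|I$, and likewise $\int P'_u\,du=|F'|I$. For unit
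vectors $\xi,\eta$, the Cauchy--Schwarz inequality now gives
\[
|\langle\lambda(f)\xi,\eta\rangle|
\le\frac1{|F|}\int|\langle\lambda(f)P_u\xi,P'_u\eta\rangle|\,du
\le12\sup_u\norm{P'_u\lambda(f)P'_u}.
\]
If $g\in\Gamma\cap\Omega'u^{-1}$, then right translation by $g^{-1}$
carries $\Gamma\cap\Omega'u^{-1}$ into $\Gamma\cap\Omega'\Omega'^{-1}$,
which lies in $\Gamma_{R^c}$ for an absolute constant $c$. As right
translations commute with $\lambda(f)$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:bernstein}
Let $R\ge2$, and let $f_1,\dots,f_k$ be independent real random
functions of mean zero, supported in $\Gamma_R$. Suppose that
$\norm{f_i}_\lambda\le L$ always, and that
$\sum_i\sum_{g,g'}|\bbE f_i(g)f_i(g')|\le L^2$. Then
$\bbE\norm{\sum_if_i}_\lambda=O(L\log R)$.
\end{lemma}

\begin{proof}
The matrix Bernstein inequality~\cite[Theorem~6.1.1]{Tropp} says that
independent $D\times D$ random matrices $Y_i$ of mean zero with
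$\norm{Y_i}\le L$ satisfy
\[
\bbE\Big\|\sum_iY_i\Big\|\le\sqrt{2v\log(2D)}+\tfrac13L\log(2D),
\]
where $v$ is the larger of $\norm{\sum\bbE Y_i^*Y_i}$ and
$\norm{\sum\bbE Y_iY_i^*}$. Take $Y_i=P\lambda(f_i)P$ with
$P=P(\Gamma_{R^c})$, so that $\log D=O(\log R)$. Since
$Y_i^*Y_i\le P\lambda(f_i)^*\lambda(f_i)P$, and similarly for
$Y_iY_i^*$, we have $v\le L^2$. Now apply Lemma~\ref{L:local}.
\end{proof}

\section{From Heisenberg subgroups to a telescoping sum}
\label{S:telescope}

In this section we construct probability measures $\mu_n$ on $\Gamma$
which escape to infinity. We cut $\mu_{n+1}-\mu_n$ into pieces whose
operator norms have a small sum, each piece living on a translate of a
Heisenberg subgroup.

A \emph{root} is a pair $ij$ of distinct indices in $\{1,2,3\}$, and
$x_{ij}(s)=I+se_{ij}$. Arrange the roots in the cyclic order
\[
12,\quad13,\quad23,\quad21,\quad31,\quad32 .
\]
If $\alpha,\beta$ are adjacent, then $e_\alpha e_\beta=e_\beta
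e_\alpha=0$. A \emph{triple} is a sequence $(\alpha,\beta,\gamma)$ of
three consecutive roots, read in either direction. It determines a
Heisenberg group
\[
H=\{I+re_\alpha+ce_\beta+se_\gamma:r,c,s\in\bbZ\}
\]
with center $x_\beta(\bbZ)$, in which
\begin{equation}\label{E:comm}
x_\alpha(r)x_\gamma(s)=x_\gamma(s)x_\alpha(r)x_\beta(\pm rs).
\end{equation}
The coordinates $r$ and $s$ are homomorphisms $H\to\bbZ$, while
$c(hh')-c(h)-c(h')$ is $r(h)s(h')$ or $s(h)r(h')$, depending on the
triple. Intervals will always be finite intervals of integers, and
$u_\alpha(I)$ denotes the uniform probability measure on $x_\alpha(I)$.

\subsection{An estimate in the Heisenberg group}

The following is a Hilbert space version of the estimates used
in~\cite{Opp,dLdlS}.

\begin{lemma}\label{L:heis}
Let $(\alpha,\beta,\gamma)$ be a triple and $t$ a positive integer. Let
$I,J,J',S$ be intervals with $|I|=T$, with $|J|,|J'|,|S|\ge t$, and with
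$J,J'\subseteq[-Tt^{1/4},Tt^{1/4}]$. Put
$D=u_\alpha(I)*(u_\beta(J)-u_\beta(J'))$. Then
$\norm{D*u_\gamma(S)}_\lambda$ and $\norm{u_\gamma(S)*D}_\lambda$ are
$O(t^{-1/8})$.
\end{lemma}

\begin{proof}
By taking adjoints, it suffices to treat $D*u_\gamma(S)$. By convexity,
\[
\norm{D*u_\gamma(S)}_\lambda^2\le\Big\|\frac1{|S|}\sum_{s\in S}
\lambda_{x_\gamma(-s)}\lambda(D)^*\lambda(D)\lambda_{x_\gamma(s)}\Big\|.
\]
The operator on the right lies in the group algebra of
$x_\alpha(\bbZ)x_\beta(\bbZ)\cong\bbZ^2$. By~\eqref{E:comm}, its Fourier
transform at $(\omega,\zeta)\in[-\frac12,\frac12]^2$ is
\begin{equation}\label{E:symbol}
|k_J(\zeta)-k_{J'}(\zeta)|^2\cdot
\frac1{|S|}\sum_{s\in S}|k_I(\omega\pm s\zeta)|^2,
\end{equation}
where $k_I(\omega)=|I|^{-1}\sum_{r\in I}e^{2\pi ir\omega}$. Recall that
$|k_I(\omega)|\le\min\{1,(2|I|\operatorname{dist}(\omega,\bbZ))^{-1}\}$.
We show that~\eqref{E:symbol} is $O(t^{-1/4})$. It vanishes when
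$\zeta=0$.

Let $\rho=\lceil t^{1/2}\rceil$. If $|\zeta|\ge1/(2\rho)$, the first
factor is $O(1/t)$ and the second is at most~$1$. Suppose that
$0<|\zeta|<1/(2\rho)$. As $s$ runs over $\rho$ consecutive integers, the
points $\omega\pm s\zeta$ are $|\zeta|$-separated modulo~$1$. So the sum
of $|k_I|^2$ over these points is $O(1+(T|\zeta|)^{-1})$. Covering $S$
by at most $2|S|/\rho$ such blocks, we find that the second factor is
$O(\rho^{-1}(1+(T|\zeta|)^{-1}))$. The first factor is
$O(\min\{1,T|\zeta|t^{1/4}\})$. The product is therefore
$O(t^{1/4}/\rho)$.
\end{proof}

\subsection{The measures}

We use three scales,
\[
t_n=2^n,\qquad N_n=2^{\lfloor n^{6/5}\rfloor},\qquad
T_n=2^{\lfloor n^{3/2}\rfloor}.
\]
Each of them eventually exceeds every fixed power of the one before, and
$T_{n+1}/T_n=2^{O(\sqrt n)}$. We consider only $n\ge n_0$, where $n_0$
is a sufficiently large integer. We stress that implied constants do not
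depend on $n_0$. Put
\[
S_n=(0,t_n],\qquad R_n=(0,t_n^3],\qquad L_n=(T_n,2T_n].
\]
The intervals $L_n$ will be called \emph{long}. An element $a\in\Gamma$
is \emph{$n$-small} if $\norm a\le2^{20n}$; then
$\norm{a^{-1}}\le2^{40n}$. A product of at most six elements
$x_\alpha(s)$ with $|s|\le t_{n+1}^3$ is $n$-small.

\begin{definition}
A \emph{cell of level $n$} is a set
\[
C=a\,x_\alpha(I)\,b\quad\text{or}\quad C=a\,x_\alpha(I)x_\beta(I')\,b,
\]
where $a,b$ are $n$-small, $\alpha,\beta$ are adjacent, and
$I,I'\in\{L_n,L_{n+1}\}$. We write $u_C$ for the uniform probability
measure on $C$. The \emph{box of level $n$} of a triple is the subset
\[
\{h\in H:T_n/2<r(h)\le4T_{n+1},\ \ |s(h)|\le t_{n+1}^3,\ \
|c(h)|\le N_nT_n\}
\]
of its Heisenberg group.
\end{definition}

A cell is the image of $I$ or $I\times I'$ under an injective map
$g_C:\bbZ^d\to\Gamma$, $d\in\{1,2\}$. The matrix $g_C(z)$ is an affine
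function of $z$, and $g_C(0)=ab$.

Let $(w_1,\dots,w_6)$ be $(12,13,23,21,31,32)$ if $n$ is even, and
$(23,13,12,32,31,21)$ if $n$ is odd. In both words any three successive
letters form a triple. Each word is obtained from the other by
exchanging positions $1,3$ and positions $4,6$. Write
\[
[I_1,\dots,I_6]_n=u_{w_1}(I_1)*\dots*u_{w_6}(I_6),
\]
and define
\[
\mu_n=[S_n,L_n,S_{n-1},S_{n-1},R_n,S_n]_n .
\]
Finally, set $\delta_{n_0}=1$, and $\delta_n=2^{-n/16}$ for $n>n_0$.

\begin{proposition}\label{P:pieces}
For each $n\ge n_0$ there are an index set $\J_n$, real functions $f_j$
for $j\in\J_n$, and a family $\cC_n$ of cells of level $n$, with
$|\J_n|,|\cC_n|\le2^{O(n)}$ and with the following properties.
\begin{enumerate}
\item For $j\in\J_n$, the function $f_j$ is supported in $a_j\Pi_jb_j$,
where $a_j,b_j$ are $n$-small and $\Pi_j$ is the box of level $n$ of
some triple.
\item $\sum_{n=n_0}^m\sum_{j\in\J_n}f_j=\mu_{m+1}$ for every $m\ge n_0$.
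\item $\sum_{j\in\J_n}\norm{f_j}_\lambda=O(\delta_n^2)$.
\item $\sum_{j\in\J_n}|f_j|\le O(1)\sum_{C\in\cC_n}u_C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We decompose $\mu_{n+1}-\mu_n$. Starting from $\mu_n$, change one
interval at a time in the following nine steps, read from left to right.
\[
\begin{array}{l|ccccccccc}
\text{position}&3&2&4&3&5&3&4&2&3\\
\text{new interval}&L_n&S_n&L_n&S_n&R_{n+1}&L_n&S_{n+1}&L_{n+1}&S_{n+1}\\
\text{long neighbor}&2&3&3&4&4&4&3&3&2
\end{array}
\]
At each step, exactly one of the five unchanged intervals is long. It is
next to the position being changed, and is listed in the last row.

Consider one step. Let $\beta$ be the root at the position being
changed, $\alpha$ the root at its long neighbor, and $\gamma$ the root
at its other neighbor. Expand the remaining three factors into point
masses. The difference of the measures after and before the step becomes
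an average of $2^{O(n)}$ functions $a*f*b$. Here $a,b$ are $n$-small,
and $f$ is $D*u_\gamma(S)$ or $u_\gamma(S)*D$ as in Lemma~\ref{L:heis}.
That lemma applies with $t=t_{n-1}$, because
$2T_{n+1}\le T_nt_{n-1}^{1/4}$. Hence $\norm f_\lambda=O(2^{-n/8})$. On
the support of $f$ we have $|c|\le2T_{n+1}(1+t_{n+1}^3)\le N_nT_n$, so
$f$ is supported in the box of level $n$ of $(\alpha,\beta,\gamma)$.
Take the terms of this average, with their weights, among the $f_j$.
Their absolute values add up to at most the sum of the two measures.
Each of these measures is an average of $2^{O(n)}$ measures $u_C$, as
one sees by expanding all factors which are not long.

After the nine steps we have reached
\[
\mu_n'=[S_n,L_{n+1},S_{n+1},S_{n+1},R_{n+1},S_n]_n .
\]
The measure $\mu_{n+1}$ is the convolution of the same six factors, with
the first and third exchanged and the fourth and sixth exchanged. Split
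each product after its third factor, as $\mu'_n=\pi*\nu$ and
$\mu_{n+1}=\pi'*\nu'$. Then
\[
\mu_{n+1}-\mu'_n=(\pi'-\pi)*\nu'+\pi*(\nu'-\nu).
\]
By~\eqref{E:comm}, the first term is an average of $2^{O(n)}$ functions
\[
a*\big(u_{13}(L_{n+1}+k)-u_{13}(L_{n+1})\big)*b,\qquad|k|\le t_{n+1}^2,
\]
where $a$, $b$ and $x_{13}(k)b$ are $n$-small. Each has $\ell^1$-norm at
most $2t_{n+1}^2/T_{n+1}\le2^{-n}$. Again by~\eqref{E:comm},
$\norm{\nu'-\nu}_1\le2t_nt_{n+1}/t_{n+1}^3\le2^{-n}$. So the second term
is a linear combination of $2^{O(n)}$ measures $a*u_{13}(L_{n+1})*b$,
with $a,b$ $n$-small and with coefficients of total modulus at most
$2^{-n}$. Add the terms of both expansions to the $f_j$, using any
triple which begins with $13$.

When $n=n_0$, add also the terms of the expansion of $\mu_{n_0}$ as an
average of measures $a*u_{13}(L_{n_0})*b$. Let $\cC_n$ consist of all
the cells which have appeared. Properties (a)--(d) follow.
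\end{proof}

We take the sets $\J_n$ to be disjoint, and call $n$ the \emph{level} of
$j\in\J_n$. Let $H_j$ be the Heisenberg group of the triple
$(\alpha,\beta,\gamma)$ attached to $j$. For $g\in\Gamma$, let $r_j(g)$
be the $\alpha$-entry of the matrix $a_j^{-1}gb_j^{-1}$. Thus $r_j$ is
linear in the entries of $g$, and $r_j(a_jhb_j)=r(h)$ for $h\in H_j$.

\subsection{Cutoff functions}

We now give each $f_j$ a partner in the Fourier algebra.

\begin{lemma}\label{L:cutoff}
For $j\in\J_n$ there is a function $\varphi_j:\Gamma\to[0,1]$, supported
in a finite subset of $a_jH_jb_j$ and equal to $1$ on $a_j\Pi_jb_j$,
such that $\norm{\varphi_j}_A=O(n^3)$ and:
\begin{enumerate}
\item if $\varphi_j(g)\ne0$, then $T_n/2<r_j(g)\le4T_{n+1}$ and
$\|a_j^{-1}gb_j^{-1}\|=O(N_nT_n)$;
\item if $0<\varphi_j(g)<1$, then $\|a_j^{-1}gb_j^{-1}\|>N_nT_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho=4T_{n+1}$, $\sigma=t_{n+1}^3$ and $\kappa=N_nT_n$, so that
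$\rho\sigma\le\kappa$. Let $F\subseteq H_j$ be defined by $|r|\le\rho$,
$|s|\le\sigma$, $|c|\le\kappa$. On $FF$ we have $|r|\le2\rho$,
$|s|\le2\sigma$ and $|c|\le3\kappa$, so $|FF|\le12|F|$. The function
\[
\psi(h)=|hF\cap FF|/|F|=|F|^{-1}\langle\lambda_h1_F,1_{FF}\rangle
\]
equals $1$ on $F$ and has $A$-norm at most $\sqrt{12}$. It is supported
in $FFF^{-1}$, where all coordinates are $O(\kappa)$. Let
\[
\varphi(h)=1_{(T_n/2,\rho]}(r(h))\,1_{[-\sigma,\sigma]}(s(h))\,\psi(h).
\]
The first two factors have norms $O(n^{3/2})$ and $O(n)$ in $B(H_j)$. So
$\varphi_j=a_j*\varphi*b_j$ has the required properties.
\end{proof}

Say that an index $k$ \emph{meets} a cell $C$ if $\varphi_k$ is not
identically zero on $C$.

\begin{lemma}\label{L:meet}
Suppose that $k\in\J_m$ meets a cell $C$ of level $n$.
\begin{enumerate}
\item We have $n/2\le m\le2n$ and $2^{-n}\le N_m/N_n\le2^n$. In
particular, at most $2^{O(n)}$ indices meet $C$.
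\item Every level set of $r_k$ has $u_C$-measure at most $1/T_n$.
\item The set $\{0<\varphi_k<1\}$ has $u_C$-measure at most
$2^{O(n)}/N_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $g\in C$ with $\varphi_k(g)\ne0$. Since $g\in C$, we have
$\log_2\norm g=n^{3/2}+O(n)$. By Lemma~\ref{L:cutoff}(a), we also have
$\log_2\norm g=m^{3/2}+O(m^{6/5})$. As $m,n\ge n_0$, this gives
$|m-n|=O(n^{7/10})$, and hence $|m^{6/5}-n^{6/5}|=O(n^{9/10})$. Part~(a)
follows.

Next, $|r_k(g_C(0))|\le2^{O(n)}<T_m/2<r_k(g)$. So the affine function
$r_k\circ g_C$ is not constant. Each of the intervals defining $C$ has
at least $T_n$ points, and (b) follows.

If $0<\varphi_k<1$ somewhere on $C$, then Lemma~\ref{L:cutoff}(b) gives
$N_mT_m\le2^{O(n)}T_n$. The function $r_k$ takes at most $4T_{m+1}$
values on the support of $\varphi_k$. By (b), that support has
$u_C$-measure at most $4T_{m+1}/T_n\le2^{O(n)}/N_m$. Together with (a),
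this proves (c).
\end{proof}

We discard the points at which some cutoff takes a fractional value. Let
\[
\Delta=\bigcup_k\{0<\varphi_k<1\},\qquad
\tilde f_j=f_j1_{\Gamma\setminus\Delta}.
\]
By Lemma~\ref{L:meet}, $u_C(\Delta)\le2^{O(n)}/N_n$ for every cell $C$
of level $n$. Therefore parts (c) and (d) of Proposition~\ref{P:pieces}
give
\begin{equation}\label{E:small}
\sum_{j\in\J_n}\|\tilde f_j\|_\lambda=O(\delta_n^2).
\end{equation}
Each $g\in\Gamma$ lies in the support of only finitely many $\varphi_j$
and only finitely many $\mu_m$. Also $\mu_m(\Delta)\to0$, because
$\mu_m$ is an average of measures $u_C$ with $C$ of level $m$. So
Proposition~\ref{P:pieces}(b) yields
\begin{equation}\label{E:telescope}
\sum_j\tilde f_j(g)=0\quad(g\in\Gamma),\qquad\text{whereas}\qquad
\sum_{n\ge n_0}\Big(\sum_{j\in\J_n}\sum_{g\in\Gamma}\tilde f_j(g)\Big)=1.
\end{equation}

\section{Separating the supports}\label{S:separate}

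We now merge the pairs $(\tilde f_j,\varphi_j)$ into one. We multiply
both members of each pair by the same sum of many random signs, and add
over $j$. By~\eqref{E:telescope}, the two resulting functions are
uncorrelated at every point of $\Gamma$. We then push the first function
onto the zero set of the second, and show that this changes it very
little in operator norm.

\subsection{Random signs with small Fourier--Stieltjes norm}

The construction below uses the pairwise independent hash functions of
Dietzfelbinger~\cite{Dietz}.

\begin{lemma}\label{L:signs}
For each integer $K\ge4$ there is a random function
$\chi:\bbZ\to\{\pm1\}$ which always satisfies $\norm\chi_B=O(K^2)$ and
has the following property. If $r_1,\dots,r_l$ are distinct integers in
$(0,2^{K-1})$, then $\bbE\,\chi(r_1)\cdots\chi(r_l)$ is zero for
$l=1,2,3$, and has modulus at most $5/8$ for $l=4$.
\end{lemma}

\begin{proof}
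Divide $\bbZ/2^K\bbZ$ into four consecutive quarters. Let $\sigma$ be
$-1$ on the first two quarters and $1$ elsewhere. Let $\sigma'$ be $-1$
on the first quarter and $1$ elsewhere. Choose
$\theta,\phi,\theta',\phi'\in\bbZ/2^K\bbZ$ independently and uniformly,
and put
\[
\chi(r)=\sigma(\theta r+\phi)\,\sigma'(\theta'r+\phi').
\]
Each factor has $B$-norm $O(K)$. Adding $2^{K-1}$ to $\phi$ changes the
sign of $\chi$, which settles the cases $l=1,3$.

Since $0<|r_2-r_1|<2^{K-1}$, the element $\theta(r_2-r_1)$ is uniform on
a subgroup containing $2^{K-2}$. It is independent of the uniform
element $\theta r_1+\phi$. So the quarters containing $\theta r_1+\phi$
and $\theta r_2+\phi$ are independent and uniform. This settles $l=2$.

For $l=4$, let $Y$ count the indices $i$ with
$\sigma'(\theta'r_i+\phi')=-1$. By pairwise independence, $\bbE Y=1$ and
$\bbE Y^2=7/4$. Hence
\[
\Pr(Y=1)\ge\bbE\,Y(2-Y)=\tfrac14,\qquad
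\Pr(Y=0)\ge\tfrac14\bbE(Y-1)(Y-4)=\tfrac3{16}.
\]
Thus $|\bbE(-1)^Y|\le5/8$. The two factors of $\chi$ are independent, so
the lemma follows.
\end{proof}

\subsection{Conditioning on a vanishing sum}

Let $V$ be a finite set, and give $\{\pm1\}^V$ the uniform probability
measure. For $S\subseteq V$, put $\eps_S=\prod_{v\in S}\eps_v$. The
Walsh coefficients of a function $W$ on $\{\pm1\}^V$ are
$\widehat W(S)=\bbE[W\eps_S]$.

\begin{lemma}\label{L:condition}
Let $Q\ge2$, $N\ge1$ and $|V|\le QN$. Let $(\eta_v)_{v\in V}$ be
integers in $[1,Q]$, with each value occurring an even number of times
and the value $1$ occurring at least $N$ times. Let $\xi\in[-1,1]^V$
satisfy $\xi\cdot\eta=0$. Then there is $W:\{\pm1\}^V\to\bbR$ such that
\begin{enumerate}
\item $\xi\cdot\eps+W(\eps)=0$ whenever $\eta\cdot\eps\ne0$;
\item $\norm W_\infty\le Q^{O(1)}N^{3/2}$;
\item $\sum_S(5/8)^{|S|}\,\widehat W(S)^4\le Q^{O(1)}N^{-1/2}$.
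\end{enumerate}
\end{lemma}

\begin{proof}
All integrals in this proof are over $|\theta|\le\pi/2$. As
$\eta\cdot\eps$ is always even,
$1_{\{\eta\cdot\eps=0\}}=\pi^{-1}\int e^{i\theta\eta\cdot\eps}\,d\theta$.
For $R\subseteq V$, let
\[
F_R(\theta)=\bbE\big[\eps_Re^{i\theta\eta\cdot\eps}\big]
=\prod_{v\in R}i\sin(\eta_v\theta)\prod_{v\notin R}\cos(\eta_v\theta).
\]
The function $F_\emptyset$ is nonnegative, because each cosine occurs an
even number of times. Also $F_\emptyset\ge1/2$ when
$|\theta|\le(Q^3N)^{-1/2}$. So
\[
p:=\Pr(\eta\cdot\eps=0)=\frac1\pi\int F_\emptyset\,d\theta
\ge\frac1\pi(Q^3N)^{-1/2}.
\]
Define
\[
U(\eps)=p^{-1}(\xi\cdot\eps)\,1_{\{\eta\cdot\eps=0\}},\qquad
W(\eps)=U(\eps)-\xi\cdot\eps.
\]
Then (a) and (b) hold, $\bbE|W|\le2QN$, and
\begin{equation}\label{E:walsh}
\widehat U(S)=\frac1{\pi p}\int\sum_{w\in V}\xi_w
F_{S\triangle\{w\}}(\theta)\,d\theta .
\end{equation}

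We claim that
\begin{equation}\label{E:coeff}
|\widehat W(S)|\le Q^{O(1)}|S|^2/N\qquad(S\subseteq V).
\end{equation}
Since $W$ is odd, $\widehat W(S)=0$ when $|S|$ is even. When
$|S|\ge N/4$, the claim follows from $\bbE|W|\le2QN$. So suppose that
$|S|$ is odd and less than $N/4$. Each set $R=S\triangle\{w\}$ then has
at most $N/2$ elements, so it omits at least $N/2$ indices with
$\eta_v=1$. Writing $\tau=Q|\theta|$ and using
$\cos\theta\le e^{-\theta^2/2}$, we get
\begin{equation}\label{E:FR}
|F_R(\theta)|\le\min\{1,\tau\}^{|R|}\,e^{-N\theta^2/4}.
\end{equation}
If $|S|\ge3$, then $\widehat W(S)=\widehat U(S)$, and
by~\eqref{E:FR} the integrand in~\eqref{E:walsh} is
\begin{equation}\label{E:integrand}
O\big((|S|\tau^2+QN\tau^4)\,e^{-N\theta^2/4}\big).
\end{equation}
If $S=\{v\}$, the term $w=v$ in~\eqref{E:walsh} contributes exactly
$\xi_v$. Thus $\widehat W(S)$ is given by the same formula with that
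term omitted. For $\tau>1$, the remaining integrand again has the
bound~\eqref{E:integrand}, by~\eqref{E:FR}. For $\tau\le1$, it equals
\[
-F_\emptyset(\theta)\tan(\eta_v\theta)
\sum_{w\ne v}\xi_w\tan(\eta_w\theta).
\]
Because $\xi\cdot\eta=0$, the last sum is
$-\xi_v\eta_v\theta+O(QN\tau^3)$, and~\eqref{E:integrand} holds here
too. The integral of~\eqref{E:integrand} is at most
$Q^{O(1)}|S|N^{-3/2}$. Dividing by $\pi p$ proves~\eqref{E:coeff}.

From the case $|S|=1$ we obtain
\[
\bbE U^2=p^{-1}\bbE[(\xi\cdot\eps)U]
=p^{-1}\sum_v\xi_v\widehat U(\{v\})\le Q^{O(1)}N^{3/2}.
\]
Since $\bbE(\xi\cdot\eps)^2\le QN$, the same bound holds for $\bbE W^2$.
By~\eqref{E:coeff},
$(5/8)^{|S|}\widehat W(S)^2\le Q^{O(1)}N^{-2}$ for all $S$. Parseval's
identity now gives (c).
\end{proof}

\subsection{The construction of the pair}

For $j\in\J_n$, let $d_j$ be the least integer power of $2$ with
\[
d_j\ge\delta_n^{-1}\|\tilde f_j\|_\lambda+\delta_n/|\J_n|.
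\]
By~\eqref{E:small},
\begin{equation}\label{E:weights}
d_j^{-1}\|\tilde f_j\|_\lambda\le\delta_n,\qquad
\sum_{j\in\J_n}d_j=O(\delta_n),\qquad d_j^{-1}\le2^{O(n)}.
\end{equation}
Give each $j\in\J_n$ its own set $V_j$ of $N_n$ labels. For $v\in V_j$,
let $\chi_v$ be the random function of Lemma~\ref{L:signs} with $K=n^2$.
All of these, over all levels, are chosen independently. Put
$\eps_v=\chi_v\circ r_j$. Wherever $\varphi_j\ne0$, the value of $r_j$
lies in the range $(0,2^{K-1})$ of that lemma. Define the random
functions
\[
X_n=\sum_{j\in\J_n}\sum_{v\in V_j}d_j^{-1}\eps_v\tilde f_j,\qquad
y=\sum_{n\ge n_0}\sum_{j\in\J_n}\sum_{v\in V_j}
\frac{d_j}{N_n}\,\eps_v\varphi_j .
\]

\begin{lemma}\label{L:first}
We always have $y\in A(\Gamma)$, with $\norm y_A=O(n_0^7)$. Moreover,
\[
\sum_n\bbE\norm{X_n}_\lambda<\infty\quad\text{and}\quad
\sum_n\bbE\langle\lambda(X_n),y\rangle=1.
\]
\end{lemma}

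\begin{proof}
Let $j\in\J_n$ and $v\in V_j$. When $a_jH_jb_j$ is translated to $H_j$,
the function $\eps_v$ becomes $\chi_v\circ r$, which has norm $O(n^4)$
in $B(H_j)$. Hence
\[
\norm{\eps_v\varphi_j}_A=O(n^7)\quad\text{and}\quad
\|d_j^{-1}\eps_v\tilde f_j\|_\lambda=O(n^4\delta_n).
\]
By~\eqref{E:weights}, $\norm y_A=O(\sum_nn^7\delta_n)=O(n_0^7)$.

For $g,g'$ in the support of $\tilde f_j$, the expectation
$\bbE\,\eps_v(g)\eps_v(g')$ vanishes unless $r_j(g)=r_j(g')$. The index
$j$ meets every cell which intersects that support. So by
Proposition~\ref{P:pieces}(d) and Lemma~\ref{L:meet}(b), the sum of
$|\tilde f_j|$ over any level set of $r_j$ is at most $2^{O(n)}/T_n$.
Since $\|\tilde f_j\|_1\le2^{O(n)}$, it follows that
\[
\sum_{j\in\J_n}\sum_{v\in V_j}\sum_{g,g'}d_j^{-2}
\big|\bbE\,\eps_v(g)\tilde f_j(g)\,\eps_v(g')\tilde f_j(g')\big|
\le\frac{2^{O(n)}N_n}{T_n}\le\delta_n^2 .
\]
The summands of $X_n$ are independent, have mean zero, and are supported
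in $\Gamma_R$ with $\log R=O(n^{3/2})$. Lemma~\ref{L:bernstein} gives
$\bbE\norm{X_n}_\lambda=O(n^6\delta_n)$, which is summable.

Finally, distinct labels are independent and $\varphi_j=1$ on the
support of $\tilde f_j$. Hence
$\bbE\,X_n(g)y(g)=\sum_{j\in\J_n}\tilde f_j(g)$ for each $g$. Now
use~\eqref{E:telescope}.
\end{proof}

\begin{lemma}\label{L:correct}
For each $n\ge n_0$ and $C\in\cC_n$ there is a random function $Z_C$
supported in $C$, with $\bbE\norm{Z_C}_\lambda\le2^{O(n)}N_n^{-1/8}$,
such that always
\begin{equation}\label{E:disjoint}
\Big(\sum_nX_n(g)+\sum_n\sum_{C\in\cC_n}Z_C(g)\Big)\,y(g)=0
\qquad(g\in\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the union of the supports of the $\tilde f_j$. Each
$g\in\Sigma$ lies in at least one, and in only finitely many, of the
cells in the disjoint union of the families $\cC_n$. Assign $g$ to one
of these cells having the least cardinality, and let $C^\circ$ be the
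set of points assigned to $C$. We shall take $Z_C$ to be supported in
$C^\circ$. Then~\eqref{E:disjoint} is trivial off $\Sigma$, and involves
a single $Z_C$ at each point of $\Sigma$. Fix $C\in\cC_n$.

\textit{Step 1: the definition of $Z_C$.} Let $g\in C^\circ$. Since
$g\notin\Delta$, every $\varphi_k(g)$ is $0$ or $1$. Let
$\J(g)=\{k:\varphi_k(g)=1\}$ and $V(g)=\bigcup_{k\in\J(g)}V_k$. The set
$\J(g)$ contains every $k$ with $\tilde f_k(g)\ne0$, and all its members
meet $C$. For $k\in\J(g)$ and $v\in V_k$, put
\[
\xi_v=\tilde f_k(g)/d_k,\qquad\eta_v=d_k/|V_k|.
\]
Writing $\eps(g)=(\eps_v(g))_{v\in V(g)}$, we have
\[
\sum_mX_m(g)=\xi\cdot\eps(g),\qquad y(g)=\eta\cdot\eps(g),\qquad
\xi\cdot\eta=\sum_k\tilde f_k(g)=0.
\]

We check the hypotheses of Lemma~\ref{L:condition}, using
Lemma~\ref{L:meet}(a) and~\eqref{E:weights}. There are at most
$2^{O(n)}$ indices in $\J(g)$, all of level at most $2n$. Each $|V_k|$
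is even and within a factor $2^n$ of $N_n$. The $\eta_v$ are powers of
$2$, so after division by the smallest of them they become integers
between $1$ and $2^{O(n)}$. By Proposition~\ref{P:pieces}(d) and the
minimality of $|C|$, we have $|\xi_v|\le2^{O(n)}/|C|$. So
Lemma~\ref{L:condition} applies to rescalings of $\xi$ and $\eta$, with
$N=\min_{k\in\J(g)}|V_k|$ and $Q=2^{O(n)}$. It provides a non-random
function $W_g$ on $\{\pm1\}^{V(g)}$ such that
\[
\big(\xi\cdot\eps+|C|^{-1}W_g(\eps)\big)(\eta\cdot\eps)=0
\quad\text{for all }\eps,
\]
and
\begin{equation}\label{E:Wg}
\norm{W_g}_\infty\le2^{O(n)}N_n^{3/2},\qquad
\sum_S(5/8)^{|S|}\,\widehat{W_g}(S)^4\le2^{O(n)}N_n^{-1/2}.
\end{equation}
Set $Z_C(g)=|C|^{-1}W_g(\eps(g))$ for $g\in C^\circ$, and $Z_C=0$
elsewhere. Then~\eqref{E:disjoint} holds.

\textit{Step 2: the norm of $Z_C$.} We use the standard bound for a
Fourier transform by a sum over additive quadruples. Let
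$B\subseteq\bbZ^d$ be the product of intervals with $g_C(B)=C$, and put
$G(z)=|C|\,Z_C(g_C(z))$. Since $C$ lies in a two-sided translate of a
subgroup isomorphic to $\bbZ^d$, the number $|C|\norm{Z_C}_\lambda$ is
the supremum norm of the Fourier transform of $G$. Its fourth power is
at most $\norm{G*G}_1^2\le|B+B|\norm{G*G}_2^2$. As $|B+B|\le4|C|$,
\begin{equation}\label{E:U2}
\norm{Z_C}_\lambda^4\le\frac4{|C|^3}
\sum_{\substack{z_1,\dots,z_4\in B\\z_1+z_2=z_3+z_4}}
G(z_1)G(z_2)G(z_3)G(z_4).
\end{equation}

Write $g_i=g_C(z_i)$. Call a quadruple in~\eqref{E:U2} \emph{degenerate}
if $r_k(g_i)=r_k(g_{i'})$ for some $i\ne i'$ and some index $k$ which
meets $C$. Any three of the $z_i$ determine the fourth. So by
Lemma~\ref{L:meet}(a) and (b), there are at most $2^{O(n)}|C|^3/T_n$
degenerate quadruples. By~\eqref{E:Wg}, they contribute at most
$2^{O(n)}N_n^6/T_n\le N_n^{-1/2}$ to the right side of~\eqref{E:U2}.

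Now take a nondegenerate quadruple. We may assume that all $g_i$ lie in
$C^\circ$. Expanding in Walsh series and using the independence of the
labels,
\[
\bbE\prod_{i=1}^4G(z_i)=\sum_{S_i\subseteq V(g_i)}\
\prod_{i=1}^4\widehat{W_{g_i}}(S_i)\
\prod_v\bbE\prod_{i:\,v\in S_i}\eps_v(g_i).
\]
If $v\in V_k$ lies in some $S_i$, then $k$ meets $C$, so the numbers
$r_k(g_i)$ are distinct. By Lemma~\ref{L:signs}, a term therefore
vanishes unless each label lies in all or none of the $S_i$, that is,
unless $S_1=S_2=S_3=S_4$. That lemma, the inequality between arithmetic
and geometric means, and~\eqref{E:Wg} now give
\[
\Big|\bbE\prod_{i=1}^4G(z_i)\Big|
\le\frac14\sum_{i=1}^4\sum_S(5/8)^{|S|}\,\widehat{W_{g_i}}(S)^4
\le2^{O(n)}N_n^{-1/2}.
\]
There are at most $|C|^3$ quadruples in all. Hence
$\bbE\norm{Z_C}_\lambda^4\le2^{O(n)}N_n^{-1/2}$, and the lemma follows.
\end{proof}

\begin{theorem}\label{T:group}
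Let $\Gamma=\SL_3(\bbZ)$. There are $X\in C^*_r(\Gamma)$ and
$y\in A(\Gamma)$ such that $\widehat X(g)y(g)=0$ for every $g\in\Gamma$,
and $\langle X,y\rangle=1$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{L:first} and~\ref{L:correct}, the expected norms of the
terms of the series
\[
X=\sum_{n\ge n_0}\lambda(X_n)+\sum_{n\ge n_0}\sum_{C\in\cC_n}\lambda(Z_C)
\]
are summable. So the series almost surely converges absolutely in
$C^*_r(\Gamma)$, and then $\widehat Xy=0$ by~\eqref{E:disjoint}. Since
$\norm y_A$ is bounded by a constant, we may take the expectation of
$\langle X,y\rangle$ term by term. This gives
\[
|\bbE\langle X,y\rangle-1|
\le O(n_0^7)\sum_{n\ge n_0}2^{O(n)}N_n^{-1/8}.
\]
The right side is less than $1$ when $n_0$ is large enough. Hence
$\langle X,y\rangle\ne0$ with positive probability. Choose such an
outcome and rescale $X$.
\end{proof}

A locally compact group $G$ satisfies \emph{Ditkin's condition at
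infinity} if $u\in\overline{uA(G)}$ for every $u\in A(G)$.

\begin{corollary}
No locally compact group containing $\SL_3(\bbZ)$ as a closed subgroup
satisfies Ditkin's condition at infinity.
\end{corollary}

\begin{proof}
We have $\langle X,y\varphi\rangle=0$ for all finitely supported
$\varphi$, and these are dense in $A(\Gamma)$. So
$y\notin\overline{yA(\Gamma)}$. If $\Gamma$ is closed in $G$, then
restriction is a contractive homomorphism of $A(G)$ onto $A(\Gamma)$, by
Herz's restriction theorem~\cite{KL}. Any extension $u\in A(G)$ of $y$
then satisfies $u\notin\overline{uA(G)}$.
\end{proof}

\section{Weak-$*$ closed bimodules and subdiagonal algebras}

We return to Cartan pairs. We first show that the Bures topology cannot
be replaced by the weak-$*$ topology in Theorem~\ref{T:known}(a). We
then show that it can be, if one considers only subdiagonal algebras.

\subsection{Bimodules with the same spectral set}

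Let a countable group $\Lambda$ act essentially freely on a standard
probability space $(\Omega,\mu)$, preserving $\mu$. Then
$\D=L^\infty(\Omega,\mu)$ is a Cartan MASA in $\M=\D\rtimes\Lambda$. We
identify the canonical unitaries with the $\lambda_g$, so that
$L(\Lambda)\subseteq\M$, and write $\tau$ for the canonical trace.

\begin{theorem}\label{T:main}
Suppose that $\Lambda$ contains a finite index subgroup of
$\SL_3(\bbZ)$, and let $(\M,\D)$ be as above. Then the weak-$*$ Spectral
Theorem fails for $(\M,\D)$. More precisely:
\begin{enumerate}
\item There are weak-$*$ closed $\D$-bimodules $B_p$, indexed by the
projections $p\in\D$, which all have the same spectral set
$\Theta(B_p)$, and which satisfy $B_p\subseteq B_{p'}$ if and only if
$p\le p'$.
\item The lattice of weak-$*$ closed $\D$-bimodules in $\M$ is not
modular. In particular, it is not isomorphic to the lattice of spectral
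sets of any Cartan inverse monoid.
\end{enumerate}
\end{theorem}

\begin{proof}
The conclusion of Theorem~\ref{T:group} passes to a finite index
subgroup $\Gamma_0\le\Gamma$. Indeed, let $E_0$ be the canonical
expectation onto $L(\Gamma_0)$, and let $g_1,\dots,g_k$ represent the
left cosets. Then $X=\sum_i\lambda_{g_i}E_0(\lambda_{g_i}^*X)$. So for
some $i$, the operator $E_0(\lambda_{g_i}^*X)$ and the function
$h\mapsto y(g_ih)$ on $\Gamma_0$ have nonzero pairing, and their
supports are disjoint. Extending by zero and rescaling, we may assume
that $X\in L(\Lambda)$ and $y\in A(\Lambda)$ satisfy $\widehat Xy=0$ and
$\langle X,y\rangle=1$.

Let $\Sigma=\{g\in\Lambda:\widehat X(g)\ne0\}$, and put
\begin{align*}
B_0&=\overline{\operatorname{span}}^{\,w*}
\{d\lambda_g:d\in\D,\ g\in\Sigma\},\\
B_1&=\{x\in\M:E(x\lambda_g^*)=0\text{ for all }g\notin\Sigma\}.
\end{align*}
These are weak-$*$ closed bimodules with $B_0\subseteq B_1$ and
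$X\in B_1$. If $x\in\M$ and $x_F$ is the partial sum of its Fourier
series over a finite set $F$, then
$E((x-x_F)^*(x-x_F))=\sum_{g\notin F}|E(\lambda_g^*x)|^2$ decreases to
zero. So $B_1$ is contained in the Bures closure of $B_0$. By
Theorem~\ref{T:known}(b), all weak-$*$ closed bimodules between $B_0$
and $B_1$ have the same spectral set.

Let $E_\Lambda$ be the trace preserving expectation of $\M$ onto
$L(\Lambda)$, so that $E_\Lambda(d)=\tau(d)I$ for $d\in\D$. The normal
functional $\omega(x)=\langle E_\Lambda(x),y\rangle$ satisfies
\[
\omega(d\lambda_g)=\tau(d)y(g),\qquad\omega(dX)=\tau(d)\qquad(d\in\D).
\]
In particular, $\omega$ vanishes on $B_0$. For a projection $p\in\D$,
define
\[
B_p=\{x\in B_1:(1-p)x\in B_0\}.
\]
This is a weak-$*$ closed bimodule between $B_0$ and $B_1$, and it
increases with $p$. If $p\not\le p'$, then
$\omega((1-p')pX)=\tau((1-p')p)>0$. Thus $pX$ lies in $B_p$ but not in
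$B_{p'}$. This proves (a).

Let $B'=\{x\in\M:E(x\lambda_g^*)=0\text{ for all }g\in\Sigma\}$. Then
$B'\cap B_1=0$, and $B_0+B'$ is weak-$*$ dense in $\M$. Therefore
\[
B_0\vee(B'\cap B_1)=B_0\ne B_1=(B_0\vee B')\cap B_1,
\]
which violates the modular law. Lattices of spectral sets are
distributive, so (b) follows.
\end{proof}

\begin{corollary}\label{C:SLd}
Let $d\ge2$, and let $(\M,\D)$ be the Cartan pair of any essentially
free probability measure preserving action of $\SL_d(\bbZ)$. The
weak-$*$ Spectral Theorem holds for $(\M,\D)$ if and only if $d=2$.
\end{corollary}

\begin{proof}
For $d\ge3$, apply Theorem~\ref{T:main}. The group $\SL_2(\bbZ)$ is
virtually free, so it has the approximation property~\cite{HK}. For
properly outer actions of such groups, the weak-$*$ closed and the
Bures-closed bimodules coincide~\cite[Theorem~2.4]{CS}.
\end{proof}

\begin{corollary}\label{C:types}
Let $(\M,\D)$ be as in Theorem~\ref{T:main}, and let $(\M_1,\D_1)$ be
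any Cartan pair. Then the weak-$*$ Spectral Theorem fails for
$(\M\mathbin{\overline\otimes}\M_1,\D\mathbin{\overline\otimes}\D_1)$.
In particular, it fails in separably acting factors of each of the types
$\mathrm{II}_1$, $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$,
$0\le\lambda\le1$.
\end{corollary}

\begin{proof}
Let $B$ be the weak-$*$ closed span of $B_0\otimes\M_1$. The operators
$X_F\otimes I\in B$ converge to $X\otimes I$ in the Bures topology. If
$\psi$ is a normal state on $\M_1$, then $\omega\otimes\psi$ vanishes on
$B$ but not at $X\otimes I$. So $B$ is not Bures-closed. For the last
statement, take an ergodic action, and let $\M_1$ be the factor of an
ergodic nonsingular transformation of the required type.
\end{proof}

\begin{remark}
These results do not characterize the Cartan pairs for which the
weak-$*$ Spectral Theorem holds. We do not know whether its validity
depends only on $\cS$, or also on the extension $\G\to\cS$.
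\end{remark}

\subsection{Subdiagonal algebras}

Being an algebra does not by itself force a weak-$*$ closed bimodule to
be Bures-closed.

\begin{example}
With the notation of Theorem~\ref{T:main}, consider the Cartan pair
$(M_2(\M),\D\oplus\D)$. The sets
\[
\A_p=\begin{pmatrix}\D&B_p\\0&\D\end{pmatrix}
\]
are distinct weak-$*$ closed algebras with
$\A_p\cap\A_p^*=\D\oplus\D$, and they all have the same Bures closure.
\end{example}

The situation changes when $\A+\A^*$ is weak-$*$ dense. Let $\Phi$ be a
faithful normal conditional expectation on a von Neumann algebra $\M$. A
weak-$*$ closed subalgebra $\A$ is \emph{subdiagonal} for $\Phi$ if
$\A\cap\A^*=\Phi(\M)$, the space $\A+\A^*$ is weak-$*$ dense, and
$\Phi|_\A$ is multiplicative. It is \emph{maximal} if no larger algebra
is subdiagonal for $\Phi$. We use two known results.

First, suppose that $\phi$ is a faithful normal state on $\M$ with
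$\phi\circ\Phi=\phi$. Xu~\cite[Theorem~1.1]{Xu} proved that a
subdiagonal algebra for $\Phi$ is maximal whenever it is invariant under
the modular group $\sigma^\phi$.

Second, let $(\M,\D)$ be a Cartan pair, let $\A\supseteq\D$ be a
weak-$*$ closed algebra, and put $\N=\A\cap\A^*$. Then $(\N,\D)$ is a
Cartan pair, and there is a faithful normal conditional expectation
$\Phi_\N:\M\to\N$; see~\cite{Aoi} and~\cite[Theorem~2.5.9]{CPZ}. The
Bures closure $\B$ of $\A$ is an algebra with $\B\cap\B^*=\N$, on which
$\Phi_\N$ is multiplicative~\cite[Lemmas~6.5 and~6.6]{DFP}.

Following~\cite{DFP}, let $\operatorname{msd}(\cS)$ denote the family of
spectral sets $A$ which are submonoids containing all idempotents of
$\cS$ and which satisfy $A\veebar A^\dag=\cS$. Here $A^\dag$ is the set
of inverses of elements of $A$.

\begin{theorem}\label{T:subdiag}
Let $(\M,\D)$ be any Cartan pair. Let $\A\supseteq\D$ be a weak-$*$
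closed subalgebra of $\M$ such that $\A+\A^*$ is weak-$*$ dense. Then
$\A$ is Bures-closed, is the weak-$*$ closed span of $\A\cap\G$, and is
maximal subdiagonal. Consequently, $\Theta$ is a bijection from the set
of all such algebras onto $\operatorname{msd}(\cS)$.
\end{theorem}

\begin{proof}
Keep the notation $\N$, $\Phi_\N$ and $\B$ from above, so that $\B$ is
subdiagonal for $\Phi_\N$. Let $\A_{\min}$ be the weak-$*$ closed span
of $\A\cap\G$. This is an algebra, and it contains $\N$ because
$(\N,\D)$ is a Cartan pair.

Put $A=\Theta(\A)=\Theta(\B)$. The only Bures-closed bimodule containing
both $\B$ and $\B^*$ is $\M$. By Theorem~\ref{T:known}(a),
$A\veebar A^\dag=\cS$. Thus every $v\in\G$ is a sum $v_1+v_2$ with
$v_1,v_2^*\in q^{-1}(A)=\A\cap\G$. It follows that
$\A_{\min}+\A_{\min}^*$ is weak-$*$ dense. So $\A_{\min}$ is subdiagonal
for $\Phi_\N$. We show that it is maximal.

Let $\psi$ be a normal state on $\D$ with support $p$. Then
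$\phi=\psi\circ E$ is a faithful normal state on $p\M p$. It is
$\Phi_\N$-invariant, since $E\circ\Phi_\N=E$ by the uniqueness of the
normal conditional expectation onto a MASA. The algebra $p\A_{\min}p$ is
subdiagonal in $p\M p$ for the restriction of $\Phi_\N$.

The modular group $\sigma^\phi$ fixes $\D p$ pointwise. If $v\in p\G p$
and $d\in\D p$, then $vd=(vdv^*)v$. Hence
$\sigma_t^\phi(v)d=(vdv^*)\sigma_t^\phi(v)$, and so
$v^*\sigma_t^\phi(v)$ commutes with $\D p$. As $\D p$ is a MASA in
$p\M p$,
\[
\sigma_t^\phi(v)=vv^*\sigma_t^\phi(v)\in v\D .
\]
Thus $p\A_{\min}p$ is $\sigma^\phi$-invariant, and is maximal by Xu's
theorem.

Now let $\A'\supseteq\A_{\min}$ be subdiagonal for $\Phi_\N$. Then
$p\A'p=p\A_{\min}p$ for every $p$ as above. These projections increase
to $I$, so $\A'=\A_{\min}$. Hence $\A_{\min}$ is maximal, and taking
$\A'=\B$ gives $\A_{\min}=\A=\B$.

Finally, by~\cite[Theorem~6.10]{DFP}, $\Theta$ is a bijection from the
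maximal subdiagonal algebras containing $\D$ onto
$\operatorname{msd}(\cS)$. This gives the last statement.
\end{proof}

\end{document}
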